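\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\mm}{\mathfrak m}
\newcommand{\LL}{\mathrm{LL}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\head}[1]{\medskip\noindent\textbf{$\bullet$ #1.}\\}

\title{\large\textbf{The Exact Uniqueness Threshold for the Incompressible Porous Media Equation\\ and Non-uniqueness with Osgood Velocity}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find all concave moduli of continuity $\mu$ that guarantee uniqueness for the unforced incompressible porous media (IPM) equation in the plane. Weak solutions with density in $L^\infty_t(C^\mu\cap L^1)$ are unique if and only if $\int_0^1 dr/\mu(r)=\infty$. Sufficiency holds for every active scalar with a bounded multiplier, including SQG. When the integral converges, we construct a compactly supported log-Lipschitz datum with a continuum of solutions in this class. The solutions are smooth away from one point, and their velocities have modulus $r(\log\log\frac1r)^{C}$. Thus an Osgood condition on the \emph{velocity} does not imply uniqueness for an active scalar: each solution is transported by its own unique flow, and these flows branch at time zero. The proof passes a perturbation through infinitely many Rayleigh--Taylor unstable layers. Each layer is switched on and off by a strain that the solution itself generates.
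\end{abstract}

\section{Introduction}

\subsection{The Incompressible Porous Media Equation}

A density $\theta$ moving under gravity through a porous medium in $\R^2$ obeys
\begin{equation}\tag{IPM}\label{IPM}
\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=\K\theta:=-\theta e_2-\nabla p,\qquad \nabla\cdot u=0,\qquad \theta|_{t=0}=\theta_0 .
\end{equation}
No force is present anywhere in this paper. Smooth solutions exist and are unique for a short time \cite{CGO}, and they can blow up \cite{Zheng}. We ask how far below the Lipschitz class uniqueness persists.

Rusin \cite{Rusin} and Azzam and Bedrossian \cite{AzB} gave uniqueness criteria based on $\nabla\theta\in\mathrm{BMO}$, and Dom\'inguez and Milman \cite{DM} gave one in spaces of Vishik type. In, Kim, Kim and Lee \cite{IKKL} recently treated a large family of active scalars by comparing flow maps. For \eqref{IPM} they allow moduli such as $r\log\log\frac1r$ for the density. They observe that the known criteria all force the velocity to be Osgood continuous, and they propose this as the natural threshold. They also point out what has to be excluded: two solutions could each have a unique flow, and the two flows could still differ. For a passive scalar, the Osgood condition on the velocity is sufficient \cite{AB} and sharp \cite{CK}.

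The published non-uniqueness results for \eqref{IPM} lie far below this range. Convex integration gives bounded solutions \cite{CFG,Shv,Sz} and solutions in $C^{\alpha}$ for $\alpha<1/9$ \cite{IV}; an extension to $\alpha<1/3$ is sketched in \cite{Zhao}. For the unforced two-dimensional Euler equations, Choi \cite{Choi}, Coiculescu \cite{Coi}, and Hou, Qin, Song and Zhang \cite{HQSZ1,HQSZ2} have proved non-uniqueness with vorticity in $L^p$, by passing an instability from fine to coarse scales. The paper \cite{HQSZ2} also finds a sharp threshold within a class of steady data. These works bound norms that every rearrangement preserves. A modulus of continuity is not preserved in this way, so for \eqref{IPM} each scale must be controlled long after its instability has acted.

We show that the exact threshold for \eqref{IPM} is the Osgood condition on the \emph{density}, and that the Osgood condition on the velocity is not sufficient.

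\subsection{Preliminaries}

\head{Moduli and Weak Solutions}
A \emph{modulus} is a continuous, increasing, concave function $\mu$ on $[0,1]$ with $\mu(0)=0$. It is \emph{Osgood} if $\int_0^1dr/\mu(r)=\infty$. The space $C^\mu$ consists of the bounded functions with $|f(x)-f(y)|\le C\mu(|x-y|)$ for $|x-y|\le1$. We write $C^{\LL}$ when $\mu(r)=r\log(e/r)$, and $\|\cdot\|_p$ for the $L^p$ norm. A \emph{weak solution} is a function $\theta\in L^\infty([0,T];L^2)$ such that
\[
\int_0^T\!\!\int\theta\,(\partial_t\zeta+\K\theta\cdot\nabla\zeta)\,dx\,dt+\int\theta_0\,\zeta(0)\,dx=0\qquad\text{for all }\zeta\in C_c^\infty([0,T)\times\R^2).
\]

\head{The Biot--Savart Law on Symmetric Functions}
The operator $\K$ has symbol $(\xi_1\xi_2,-\xi_1^2)/|\xi|^2$; the convention of \cite{IKKL} is obtained by $\theta\mapsto-\theta$. Thus $\int f(\K f)_2=-\|\K f\|_2^2$. Off the support of $f$ we have $\K f=G*f$, where
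\[
G(x)=\frac{(-2x_1x_2,\;x_1^2-x_2^2)}{2\pi|x|^4}.
\]
We call $f$ \emph{symmetric} if it is even in $x_1$ and odd in $x_2$. The equation preserves this class. Put $J=\operatorname{diag}(-1,1)$. For symmetric $f$ vanishing near the origin, we have $\nabla\K f(0)=\cS[f]J$. The \emph{strain} $\cS$ and the \emph{moment} $\mm$ are
\[
\cS[f]=\int\frac{z_2(3z_1^2-z_2^2)}{\pi|z|^6}f(z)\,dz,\qquad \mm[f]=\int z_2f(z)\,dz .
\]

\begin{lemma}\label{far}
Let $f\in L^1\cap L^2$ be symmetric.
\begin{enumerate}[label=(\alph*)]
\item If $f=0$ in $B_R$ and $|x|\le r\le R/2$, then $|\cS[f]|+|\K f(x)|/|x|\le CR^{-2}\|f\|_2$, and
\[
r^{m-1}\big|\nabla^m(\K f-\cS[f]Jx)\big|\le C_m(r/R)^2\|\nabla f\|_\infty\qquad(m\ge0).
\]
\item If $f=0$ outside $\overline{B_R}$ and $|x|\ge2R$, then
\[
|\nabla^m\K f(x)|\le C_mR\|f\|_1|x|^{-3-m},\qquad |\K f(x)+\mm[f]\partial_2G(x)|\le CR^3\|f\|_1|x|^{-5}.
\]
\end{enumerate}
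\end{lemma}
\begin{proof}
Both $f$ and $\K f$ are odd under $x\mapsto-x$. For (a), expand $G(x-z)$ in $x$. The terms of order $0$ and $2$ drop out. Then use Cauchy--Schwarz, or $|f(z)|\le\|\nabla f\|_\infty|z|$. For (b), expand in $z$. The moments of order $0$ and $2$ vanish, and so does $\int z_1f$.
\end{proof}

\head{Strained Coordinates}
Let $M_d=e^{dJ}$. If $x=rM_dX$ and $f(x)=rF(X)$, then $r^{-1}M_d^{-1}\K f(x)=\K_dF(X)$, where
\begin{equation}\label{Kd}
\K_d\ \text{ has symbol }\ \frac{e^{-d}(\xi_1\xi_2,-\xi_1^2)}{\xi_1^2+e^{-4d}\xi_2^2},\qquad\text{of size at most }\min\{e^{|d|},\,e^{3|d|}|\xi_1/\xi_2|\}.
\end{equation}
We write its second component as $-e^{-d}P_d$. Then $P_d$ is self-adjoint and $0\le P_d\le1$. If $d=d(t)$, a velocity $u$ becomes $r^{-1}M_d^{-1}(u-d'Jx)$ in the variable $X$.

\subsection{Main Results}

\begin{theorem}\label{T1}
Let $\mu$ be an Osgood modulus. Then \eqref{IPM} has at most one weak solution in $L^\infty([0,T];C^\mu\cap L^1)$ with a given datum. The same holds if $\K$ is any Fourier multiplier with bounded symbol that produces real, divergence-free fields.
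\end{theorem}

\begin{theorem}\label{T2}
Let $\mu$ be a modulus that is not Osgood, and let $T>0$. There is a compactly supported $\theta_0\in C^{\LL}$ from which \eqref{IPM} has a continuum of weak solutions in $L^\infty([0,T];C^\mu\cap L^1)$. No two of them agree on an interval $[0,\tau]$ with $\tau>0$. Each has the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\theta$ is continuous, supported in the unit ball, and smooth in $x$ away from the origin. It is bounded in $C^{\LL}$ on $[\tau,T]$ for every $\tau>0$.
\item For an absolute exponent $C_*$, all $t\in[0,T]$ and all $0<|x-y|\le1$,
\begin{equation}\label{vel}
|u(t,x)-u(t,y)|\le C|x-y|\Big(\log\log\frac{30}{|x-y|}\Big)^{C_*}.
\end{equation}
In particular $u$ has a unique, measure-preserving flow, and $\theta$ is transported by it.
\end{enumerate}
\end{theorem}

\begin{corollary}
Uniqueness for \eqref{IPM} holds in $L^\infty_t(C^\mu\cap L^1)$ if and only if $\mu$ is Osgood.
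\end{corollary}

\head{The threshold for the density}
For $\mu(r)\simeq r(\log\frac1r)^\gamma$, uniqueness holds exactly when $\gamma\le1$. The criterion of \cite{IKKL} reaches $\gamma=0$, up to iterated logarithms. Theorem \ref{T1} therefore gains a full logarithm, for SQG as well as for IPM. Theorem \ref{T2} shows that nothing more can be gained for IPM.

\head{The role of the velocity}
The modulus in \eqref{vel} is much smaller than the log-Lipschitz one. So the branching of flow maps discussed in \cite{IKKL} does occur, well inside the Osgood class. To our knowledge this is the first such example for an incompressible active scalar.

\head{What is not proved}
Our datum is log-Lipschitz but not Lipschitz. We do not know whether Lipschitz velocities force uniqueness for rough densities. We make no non-uniqueness claim for SQG.

\subsection{Proof of the Main Theorems and Ideas of Proof}

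The theorems follow from two propositions.

\begin{proposition}\label{P1}
Let $\mu$ be any modulus and $\K$ as in Theorem \ref{T1}. Let $\theta,\tilde\theta$ be weak solutions in $L^\infty([0,T];C^\mu\cap L^1)$ with the same datum. Then $x(t)=\|\tilde\theta(t)-\theta(t)\|_2$ is continuous, $x(0)=0$, and there is $C_0\ge1$ such that
\[
x(t)\le C_0\big(x(s)+\mu(\ell)^{1/2}\big)\exp\big(C_0(t-s)\mu(\ell)/\ell\big),\qquad s\le t,\quad 0<\ell\le1 .
\]
\end{proposition}

\begin{proposition}\label{P2}
Suppose that $\mu$ is not Osgood. There are $T>0$, $\mathcal E_0>0$ and an annulus $\cA$ with the following property. For every large $n$, \eqref{IPM} has smooth solutions $\theta^{n,\varepsilon}$ on $[0,T]$, $0\le\varepsilon\le\varepsilon_n$, supported in the unit ball, such that:
\begin{enumerate}[label=(\alph*)]
\item Uniformly in $n$ and $\varepsilon$, they are bounded in $L^\infty_tC^\mu$, in $C^{\LL}$ at $t=0$ and on each $[\tau,T]$, and in $L^\infty_tC^m(\{|x|\ge\tau\})$ for all $m$ and $\tau>0$. They also satisfy \eqref{vel} uniformly.
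\item $\sup_\varepsilon\|\theta^{n,\varepsilon}(0)-\theta^{n,0}(0)\|_\infty\to0$ as $n\to\infty$.
\item $\mathcal E[\theta^{n,\varepsilon}]:=\int_0^T\|\K(\mathbf 1_{\cA}\theta^{n,\varepsilon})\|_2^2\,dt$ takes every value in $[\mathcal E_0/2,\mathcal E_0]$ as $\varepsilon$ varies.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T1}]
Put $M=2eC_0$, and for large $j$ choose $\ell_j$ with $\mu(\ell_j)=M^{-2j}$. If $x(s)\le M^{-j}$, then Proposition \ref{P1} gives $x(t)\le M^{-(j-1)}$ for $0\le t-s\le\ell_j/(C_0\mu(\ell_j))$. These time steps have infinite sum, because $\int_{\ell_{j+1}}^{\ell_j}dr/\mu\le M^2\ell_j/\mu(\ell_j)$. Fix a large $j_1$ and iterate downward from a sufficiently large $j$. This gives $x\le M^{-j_1}$ on $[0,T]$. Hence $x\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The scaling $\theta\mapsto c\,\theta(ct,x)$ reduces us to the time $T$ of Proposition \ref{P2}. Pass to a subsequence along which $\theta^{n,0}(0)$ converges uniformly to some $\theta_0\in C^{\LL}$. Given $e_*\in[\mathcal E_0/2,\mathcal E_0]$, choose $\varepsilon=\varepsilon(n)$ with $\mathcal E[\theta^{n,\varepsilon}]=e_*$. These solutions are bounded in $L^\infty_tC^\mu$, and their time derivatives are bounded in $L_t^\infty H^{-1}$. So a further subsequence converges uniformly on $[0,T]\times\R^2$, and the velocities converge in $C_tL^2$.

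The limit $\theta$ is a weak solution. Its datum is $\theta_0$ by (b), it inherits the bounds (a), and $\mathcal E[\theta]=e_*$. Different values of $e_*$ therefore give different solutions. By \eqref{vel} the flows converge as well, so $\theta$ is transported by its flow. Finally, two of these solutions that agree on $[0,\tau]$ also agree on $[\tau,T]$, by (i) and Theorem \ref{T1}.
\end{proof}

\head{Ideas of Proof}
A horizontal layer of thickness $h$ in which $\partial_2\theta=A>0$ produces almost no velocity, but it amplifies perturbations at the rate $A$. We place such layers at scales $h_k\to0$ near the origin. A perturbed layer releases potential energy, and this lowers its moment $\mm$. The resulting dipole field has a definite sign and perturbs the next larger layer. That layer needs a time $\Delta_k\simeq\log(1/h_k)/A_k$ to make up for the change of scale. With $A_k\simeq\mu(h_k)/h_k$, the sum of these times is finite exactly when $\mu$ is not Osgood.

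A layer that stayed unstable would go on to mix, and the modulus would be lost. We therefore compress each layer vertically during a window of length $\Delta_k$ only, and keep it dilated at all other times. The dilation factor needed is only a power of $k\simeq\log\log(1/h_k)$, which explains \eqref{vel}. The strain comes from many weak blobs at separated scales. We shape them so that the deformation $D$ felt inside the blob with label $\sigma$ solves, up to small errors,
\[
\partial_\sigma\partial_tD+D=c(\sigma).
\]
This equation has a bounded Riemann function, and the choice of $c$ lets us prescribe $D$ at each layer. The blobs are stable forward in time and the layers are stable backward in time. We obtain a reference solution by prescribing the blobs at $t=0$ and the layers at $t=T$. We then perturb the finest layer, and increase the perturbation until some layer releases a threshold amount of energy. The main lemma shows that this layer must be the coarsest one.

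Several ingredients come from earlier work. Seeding the finest level of a truncated cascade is the strategy of \cite{Choi,HQSZ1,HQSZ2}, and the scale counting above parallels that of \cite{HQSZ2}. Strain accumulated over many scales goes back to \cite{BC}. It was used for IPM in \cite{BCM}, and effective equations in time and logarithmic scale appear in \cite{EJ}. The symmetry class and the potential energy identity were used in \cite{KY}. Proposition \ref{P1} rests on the commutator of \cite{CET}.

\subsection*{Organization of the paper}
Section \ref{s2} proves Proposition \ref{P1}. Section \ref{s3} introduces the layers and blobs and estimates them. Section \ref{s4} proves Proposition \ref{P2}. The Appendix constructs the blob profiles and the function $c$.

\section{Proof of Proposition \ref{P1}}\label{s2}

Let $\theta_\ell=\eta_\ell*\theta$ be a standard mollification at scale $\ell$. For $|z|\le\ell$, interpolation between $L^1$ and $L^\infty$ gives $\|\theta(\cdot-z)-\theta\|_2\le C\mu(\ell)^{1/2}$. The same bound holds for $u$, since $\K$ is bounded on $L^2$ and commutes with translations. As $\nabla\cdot u=0$,
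\[
\partial_t\theta_\ell+u\cdot\nabla\theta_\ell=-\int\nabla\eta_\ell(z)\cdot\big(u(x-z)-u(x)\big)\big(\theta(x-z)-\theta(x)\big)\,dz .
\]
The right side has $L^2$ norm at most $C\mu(\ell)^{3/2}/\ell$. Also $\|\nabla\theta_\ell\|_\infty\le C\mu(\ell)/\ell$.

Let $\delta=\tilde\theta-\theta$. Then $\|\delta-\delta_\ell\|_2\le C\mu(\ell)^{1/2}$, and $\delta_\ell$ is Lipschitz in time with values in $L^2$, with $\delta_\ell(0)=0$. Hence $\delta\in C_tL^2$ and $\delta(0)=0$. Subtracting the two equations, we find that $\partial_t\delta_\ell+\tilde u\cdot\nabla\delta_\ell+\K\delta\cdot\nabla\theta_\ell$ has $L^2$ norm at most $C\mu(\ell)^{3/2}/\ell$. Therefore
\[
\frac d{dt}\|\delta_\ell\|_2\le C\frac{\mu(\ell)}\ell\big(\|\delta_\ell\|_2+\mu(\ell)^{1/2}\big),
\]
and Gr\"onwall's inequality finishes the proof. \qed

\section{Layers and Blobs}\label{s3}

From now on $\mu$ is not Osgood.

\subsection{The Pieces}

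\head{Scales and windows}
The levels are the integers $k\ge k_0$. The number $k_0$ is chosen last, and large. Set
\[
L_k=\exp(100^k),\qquad h_k=L_k^{-100}=L_{k+1}^{-1},\qquad \Delta_k=\max\Big\{k^{-2},\,10^6\,100^k\frac{h_k}{\mu(h_k)}\Big\},\qquad A_k=\frac{10^6\,100^k}{\Delta_k}.
\]
Since $r/\mu(r)$ is nondecreasing, $\int_{h_k}^{h_{k-1}}dr/\mu\ge99\cdot100^kh_k/\mu(h_k)$. Thus $\sum\Delta_k<\infty$. This is the only use of the failure of the Osgood condition. Put
\[
t_k=\sum_{j\ge k}\Delta_j,\qquad T=t_{k_0}\le1,\qquad W_k=(t_{k+1},t_k),\qquad H_k=3\log k .
\]
Then
\begin{equation}\label{Ak}
10^6\,100^k\le A_k\le\min\{10^6k^2100^k,\ \mu(h_k)/h_k\}.
\end{equation}
By rescaling a fixed bump, choose $\beta_k\in C_c^\infty(W_k)$ with $-H_k\le\beta_k\le0$, equal to $-H_k$ on the middle third of $W_k$, and such that
\[
\|\beta_k'\|_1=2H_k,\qquad \|\beta_k^{(m)}\|_1\le C_mH_k\Delta_k^{1-m}.
\]

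We drop the index $k$ when the level is clear. Constants $C$ never depend on $k$, $k_0$, or the truncation level $n$ below. We write
\[
X\lesssim Y\quad\text{or}\quad X=O(Y)\qquad\text{if}\qquad |X|\le\exp(C\,100^k/k)\,Y .
\]
Thus $A_k^C\lesssim1$ and $\exp(k^C)\lesssim1$, while the implicit factor is smaller than any fixed positive power of $L_k$. The notation means the same at the levels $k$ and $k+1$. Fix an even smooth cutoff $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

\head{Blobs}
Let $\Sigma_k=k^{10}$ and $g=g_k=k^{-p}$, where the integer $p\ge30$ will be fixed in Lemma \ref{blob}. Divide $(\Sigma_{k-1},\Sigma_k]$ into intervals of length $g$. Level $k$ has one blob for each interval, labelled by its right endpoint $\sigma$. In increasing order of $\sigma$, the blobs have radii $r=L^{-50},\,gL^{-50},\,g^2L^{-50},\dots$. There are at most $k^{p+10}$ of them, so all these radii satisfy $L^{-50}\lesssim r\le L^{-50}$.

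The blob $\sigma$ has initial value $g\,r\,b(x/r)$. Here $b$ is the profile of Lemma \ref{profile} with parameter $c(\sigma)$, and $c$ is the function of Lemma \ref{goursat}. We assign to this blob the annulus $\{k^{-200}r\le|x|\le k^{200}r\}$.

\head{Layers}
Fix a smooth odd function $F$ with $0\le F'\le1$, such that $F'$ is supported in $\{1\le|y|\le4\}$ and $F'=1$ on $[2,3]$. The model for the layer of level $k$ is
\[
\Theta^\circ(X)=A\,F(X_2)\,\chi(X_2/L)\,\chi(X_1/L^9).
\]
Its support has area at most $16L^{10}$, and
\begin{equation}\label{gradmodel}
\nabla\Theta^\circ=A f e_2+O(L^{-1}),\qquad f(X):=F'(X_2)\chi(X_1/L^9)\in[0,1].
\end{equation}
We denote the layer by $\rho_k$ and assign to it the annulus $\{k^{-4}h\le|x|\le k^4L^9h\}$.

\head{The equation for one piece}
Fix $n>k_0$. List the blobs and layers of the levels $k_0,\dots,n$ from the outside inward as \emph{pieces} $\theta_1,\theta_2,\dots$. Their annuli $\cA_i=\{r_i^-\le|x|\le r_i^+\}$ are widely separated. A function in $C([0,T];L^2)$ is \emph{admissible} for the index $i$ if it is symmetric, supported in $\cA_i$, and bounded by $r_i^+$. We consider
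\begin{equation}\label{piece}
\partial_t\theta_i+\K(\theta_i+\theta^{\out}+\theta^{\inn})\cdot\nabla\theta_i=0,\qquad \theta^{\out}=\sum_{j<i}\theta_j,\qquad \theta^{\inn}=\sum_{j>i}\vartheta_j,
\end{equation}
where the $\vartheta_j$ are arbitrary admissible functions. If $\vartheta_j=\theta_j$ for all $j$, then $\sum\theta_i$ solves \eqref{IPM}.

The field $\K(\theta^{\out}+\theta^{\inn})$ is smooth and divergence-free near $\cA_i$. After cutting it off, the usual $H^m$ theory for \eqref{IPM} (see \cite{CGO}) applies to \eqref{piece} in both time directions. Smooth symmetric data have a unique smooth symmetric solution. It continues as long as its support stays inside $\cA_i$ and $\|\nabla\theta_i\|_\infty+\|\nabla\K\theta_i\|_\infty$ stays bounded, and these bounds control all higher norms.

Put $S=\cS[\theta^{\out}]$ and $u^{\ext}=\K(\theta^{\out}+\theta^{\inn})-SJx$. We use the coordinates
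\begin{align*}
\text{blob:}&\quad d(t)=\textstyle\int_0^tS,&&x=rM_dX,&&\theta_i(t,x)=g\,r\,Q(t,X),\\
\text{layer:}&\quad d(t)=H_k+\textstyle\int_0^tS,&&x=hM_dX,&&\rho_k(t,x)=h\,\Theta(t,X).
\end{align*}
For a layer we also set $E=\Theta-\Theta^\circ$ and $a(t)=Ae^{-d(t)}$. We denote by $V^{\ext}$ the field $r^{-1}M_d^{-1}u^{\ext}$, with $r=h$ for a layer. We denote by $\Omega$ the image of $\cA_i$ in the variable $X$.

A piece is \emph{regular} if it is smooth and admissible, its support lies in the interior of $\cA_i$, and the following bounds hold on $[0,T]$:
\begin{align}
\text{blob:}&\quad |d|\le20\log k,\qquad \|\nabla\theta_i\|_\infty+\|\nabla\K\theta_i\|_\infty\le1,\qquad |\cS[\theta_i]-g(c(\sigma)-d)|\le gk^{-30};\label{regb}\\
\text{layer:}&\quad |d-H_k-\beta_k|\le1,\qquad |d'|\le k^{11},\qquad \|E\|_{H^3}\le L^{-1},\qquad \sup_{X\in\supp\Theta}\operatorname{dist}(X,\supp\Theta^\circ)\le\tfrac12 .\label{regl}
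\end{align}

We record some consequences for layers. The first bound in \eqref{regl} gives $-1\le d\le H_k+1$. Together with \eqref{Ak}, it also gives
\begin{equation}\label{abounds}
\frac{100^k}{k^3}\le a\le eA,\qquad a\le\frac{C\,100^k}k\ \text{ off }W_k,\qquad \int_{W_k}a\ge10^5\,100^k,\qquad\int_0^Ta\le3\cdot10^6\,100^k .
\end{equation}
Since $\Theta^\circ$ is odd in $X_2$, its primitive in $X_2$ has compact support. So \eqref{Kd} gives, for each fixed $m$,
\begin{equation}\label{modelvel}
\|\K_d\Theta^\circ\|_{H^m}\lesssim\|\partial_1\partial_2^{-1}\Theta^\circ\|_{H^m}\lesssim L\cdot L^{-9}\cdot L^{5}=L^{-3}.
\end{equation}
A regular layer therefore satisfies
\begin{equation}\label{layerphys}
\|\nabla\rho_k\|_\infty\le a+1,\quad \|\rho_k\|_\infty\le CAh,\quad \|\rho_k\|_1\lesssim h^3L^{10},\quad h^{-1}\|\K\rho_k\|_\infty+\|\nabla\K\rho_k\|_\infty\lesssim L^{-1}.
\end{equation}

\subsection{Estimates for One Piece}

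In the next three lemmas we assume that \emph{all pieces outside the piece $i$ are regular} and that the $\vartheta_j$ are admissible.

\begin{lemma}\label{strain}
The bounds on $d$ and $d'$ in \eqref{regb} or \eqref{regl} hold for the piece $i$.
\end{lemma}
\begin{proof}
For each blob $\sigma$ outside the piece $i$, let $D(\sigma,t)$ be the integral over $[0,t]$ of the total strain of that blob and all pieces outside it. Put $D(\Sigma_{k_0-1},t)=0$, and interpolate linearly in $\sigma$.

Consider such a blob, of level $j$. At most one layer lies between it and the preceding blob. By \eqref{layerphys}, the strain of that layer is at most $L_{j-1}^{-1/2}$, which is much smaller than $g_jj^{-30}$. Hence \eqref{regb} gives
\[
\big|\partial_tD(\sigma,t)-\partial_tD(\sigma-g_j,t)-g_j\big(c(\sigma)-D(\sigma-g_j,t)\big)\big|\le2g_jj^{-30}.
\]
In particular, both $D$ and $\partial_tD$ change by at most $Cg_j\log j$ across the interval. The function $c$ changes by at most $2H_jg_j$ across it. Thus $|\partial_\sigma\partial_tD+D-c|\le j^{-20}$ for $\sigma\in(\Sigma_{j-1},\Sigma_j)$, and Lemma \ref{goursat} applies.

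For a blob, $d$ differs from the last value of $D$ by at most $L_{k-1}^{-1/2}$, so $|d|\le20\log k$. For a layer, $d=H_k+D(\Sigma_k,\cdot)$. Summing the increments gives $|d'|\le C\Sigma_k\log k\le k^{11}$.
\end{proof}

\begin{lemma}\label{blob}
Let $p$ be a sufficiently large absolute constant. If the piece $i$ is a blob, then the solution of \eqref{piece} with the prescribed initial value exists on $[0,T]$ and is regular.
\end{lemma}
\begin{proof}
In this proof the exponents $C$ do not depend on $p$. We have
\[
\partial_tQ+(g\K_dQ+V^{\ext})\cdot\nabla Q=0,\qquad Q(0)=b,\qquad e^{|d|}\le k^{20}.
\]
We estimate $V^{\ext}$ in $C^4(\Omega)$ by Lemma \ref{far}. The outer blobs of level $k$ have Lipschitz constant at most $1$ and contribute at most $k^Cg^2$. The earlier levels have Lipschitz constant $\lesssim1$, and they lie at distance $\gtrsim L^{-1}$ from the origin. They contribute $O(L^{-98})$. The function $\theta^{\inn}$ has both radius and size at most $k^{200}gr$, and it contributes at most $k^Cg^4$. So $\|V^{\ext}\|_{C^4(\Omega)}\le k^Cg$, and
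\[
\frac d{dt}\|Q\|_{H^4}\le k^Cg\,(1+\|Q\|_{H^4})\|Q\|_{H^4}.
\]
Recall that $\|b\|_{H^4}\le k^C$. For large $p$, a continuity argument gives $\|Q\|_{H^4}\le2\|b\|_{H^4}$ on $[0,T]$. Moreover the support of $Q$ moves by at most $k^Cg\le\frac12$, and $\|Q-b\|_1\le k^Cg$. It follows that
\[
\|\nabla\theta_i\|_\infty+\|\nabla\K\theta_i\|_\infty\le k^Cg,\qquad \big|\cS[\theta_i]-g\,\cS[b\circ M_d^{-1}]\big|\le k^Cg^2 .
\]
Lemma \ref{profile} now gives \eqref{regb} for large $p$.
\end{proof}

The exponent $p$ is now fixed, and constants may depend on it. Put $N=10^9$.

\begin{lemma}\label{layer}
Let the piece $i$ be the layer of level $k$. Then, for $0\le m\le N$,
\begin{equation}\label{Vext}
|\nabla^mV^{\ext}|\lesssim L^{-70}\quad\text{on }\Omega .
\end{equation}
\begin{enumerate}[label=(\alph*)]
\item The solution of \eqref{piece} with $E(T)=0$ exists on $[0,T]$ and is regular. It satisfies $\|E\|_2\lesssim L^{-3}$ and $\|E\|_{H^N}\le L^{4\cdot10^6}$, and $\supp\Theta$ lies within $1/8$ of $\supp\Theta^\circ$.
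\item Let $\rho_k$ be a smooth admissible solution on $[0,T]$. Suppose that $\|E(0)\|_2\lesssim L^{-3}$, that $\|E(0)\|_{H^N}\le2L^{4\cdot10^6}$, and that $\supp\Theta(0)$ lies within $1/8$ of $\supp\Theta^\circ$. If
\begin{equation}\label{thresh}
\int_0^{t_k}\|\K\rho_k\|_2^2\,dt\le h^4L^{-4},
\end{equation}
then $\rho_k$ is regular.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $\theta^{\out}$ has Lipschitz constant $\lesssim1$ and lies at distance $\gtrsim L^{-50}$ from the origin, while $r_i^+\lesssim L^{-91}$. By Lemma \ref{far}(a), it contributes $O(L^9\cdot L^{-82})$ to \eqref{Vext}. The function $\theta^{\inn}$ has radius and size $\lesssim L^{-5000}$, so it is negligible by Lemma \ref{far}(b). This proves \eqref{Vext}.

Put $U=\K_d\Theta^\circ+V^{\ext}$ and $V=\K_dE+U$. Since $|\Omega|\lesssim L^{18}$, the norms of $U$ in $H^N(\Omega)$ and $C^N(\Omega)$ are $O(L^{-3})$, by \eqref{modelvel}. The equation is
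\begin{equation}\label{Eeq}
\partial_tE+V\cdot\nabla E=-V\cdot\nabla\Theta^\circ=afP_dE+R,\qquad\|R\|_2\lesssim L^{-1}\|E\|_2+L^{-3},
\end{equation}
where we used \eqref{gradmodel}. We work on a maximal interval, starting from $T$ in (a) and from $0$ in (b), on which the last two bounds in \eqref{regl} hold. There $|V|\lesssim L^{-1}$ on $\Omega$. So the support moves by less than $1/8$, and only the bound on $\|E\|_{H^3}$ remains to be improved.

\emph{The $L^2$ norm in (a).} Let $\omega=(1+Af)^{-1}$. Then $1\lesssim\omega\le1$, $|\nabla\omega|\lesssim1$, and $af\omega=e^{-d}(1-\omega)$. Since $0\le P_d\le1$,
\[
\int(1-\omega)E\,P_dE\ \ge\ \|P_dE\|_2^2-\|\omega E\|_2\|P_dE\|_2\ \ge\ -\frac14\int\omega E^2 .
\]
Multiply \eqref{Eeq} by $\omega E$, and use $e^{-d}\le e$ and $|V\cdot\nabla\omega|\le\omega$. We obtain
\[
-\frac d{dt}\int\omega E^2\le C\int\omega E^2+O(L^{-6}).
\]
Hence $\|E\|_2\lesssim L^{-3}$.

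\emph{The $L^2$ norm in (b).} For $t\le t_k$, write $V=\K_d\Theta+V^{\ext}$. The first equality in \eqref{Eeq} gives
\[
\frac d{dt}\|E\|_2\lesssim h^{-2}\|\K\rho_k\|_2+L^{-3}.
\]
So \eqref{thresh} implies $\|E\|_2\lesssim L^{-2}$. For $t\ge t_k$, the second equality gives $\frac d{dt}\|E\|_2\le(a+1)\|E\|_2+O(L^{-3})$. The window $W_k$ has passed, so by \eqref{abounds} the bound $\|E\|_2\lesssim L^{-2}$ persists.

\emph{The $H^N$ norm.} Differentiate the first equality in \eqref{Eeq} up to $N$ times. By the usual commutator estimate, the transport term contributes $O(\|E\|_{H^3}+L^{-3})\|E\|_{H^N}$, which is at most $\|E\|_{H^N}$. In $\K_dE\cdot\nabla\Theta^\circ$, the terms with all derivatives on $E$ contribute at most $(a+1)\|E\|_{H^N}$. The other terms are $O(\|E\|_{H^{N-1}})$, which is at most $\|E\|_{H^N}+O(\|E\|_2)$ by interpolation. Finally $\|U\cdot\nabla\Theta^\circ\|_{H^N}\lesssim L^{-3}$. Therefore
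\[
\Big|\frac d{dt}\|E\|_{H^N}\Big|\le(a+C)\|E\|_{H^N}+1 .
\]
By \eqref{abounds}, $\|E\|_{H^N}\le L^{4\cdot10^6}$ in (a), and $\|E\|_{H^N}\le L^{10^7}$ in (b). In both cases
\[
\|E\|_{H^3}\le C\|E\|_2^{1-3/N}\|E\|_{H^N}^{3/N}\le L^{-3/2}.
\]
This closes the continuity argument.
\end{proof}

\section{Proof of Proposition \ref{P2}}\label{s4}

\subsection{The Reference Solution and Its Perturbations}

The admissible families $(\vartheta_i)$ form a closed convex subset of a finite product of copies of $C([0,T];L^2)$. Given such a family, solve \eqref{piece} for $i=1,2,\dots$ in turn. Use Lemma \ref{blob} for the blobs and Lemma \ref{layer}(a) for the layers. All the resulting pieces are regular, and hence admissible.

The map $(\vartheta_i)\mapsto(\theta_i)$ has relatively compact range, because the pieces are bounded in $C^1_{t,x}$. It is continuous, because the pieces are bounded in every $H^m$ and are uniquely determined by their equations and data. Schauder's theorem gives a fixed point. Its sum $\theta=\theta^{n,0}$ is a smooth solution of \eqref{IPM} on $[0,T]$. By Lemma \ref{layer}(a) and \eqref{modelvel},
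\begin{equation}\label{quiet}
\|\K\rho_k(t)\|_2^2\lesssim h_k^4L_k^{-6}\qquad(k_0\le k\le n,\ \ 0\le t\le T).
\end{equation}

Fix a symmetric $\psi\in C_c^\infty(\{|X_1|<1,\ 2<|X_2|<3\})$ with $\mm[\psi]=1$. For $0\le\varepsilon\le L_n^{-4}$, let $\tilde\theta=\theta^{n,\varepsilon}$ be the smooth solution whose initial pieces are those of $\theta$, except that in the last layer
\[
\tilde\Theta(0)=\Theta(0)-\varepsilon n^{-3}\psi .
\]
Since $e^{d(0)}=n^3$, this lowers $\mm[\rho_n(0)]$ by exactly $\varepsilon h_n^4$. The pieces $\tilde\theta_i$ are the initial pieces transported by $\tilde u$. A tilde marks quantities that belong to $\tilde\theta$, and $\delta$ denotes differences, as in $\delta\theta_i=\tilde\theta_i-\theta_i$. Define
\[
I_k(t)=\varepsilon\mathbf 1_{k=n}+h_k^{-4}\int_0^t\|\K\tilde\rho_k\|_2^2\,ds .
\]

Call $\varepsilon$ \emph{good} if $\tilde\theta$ exists on $[0,T]$, each piece stays in its annulus, and $I_k(t_k)\le L_k^{-4}$ for all $k$. If $\varepsilon$ is good, then Lemmas \ref{blob} and \ref{layer}(b), applied from the outside inward, show that all the pieces $\tilde\theta_i$ are regular. The main step is the following.

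\begin{lemma}\label{transfer}
If $\varepsilon$ is good and $k_0\le k<n$, then $I_{k+1}(t_{k+1})<L_{k+1}^{-4}$.
\end{lemma}

\subsection{An Adjoint Solution}

In this subsection and the next, $L,h,A,d,a,\Theta$ refer to the layer $\rho_k$ of the reference solution, and $0\le t\le t_k$. Put
\[
\Gamma(t)=\int_0^ta,\qquad \Lambda(t)=e^{\Gamma(t_k)-\Gamma(t)} .
\]
By \eqref{abounds}, $\Lambda(t)$ is the largest amplification the layer can produce between the times $t$ and $t_k$, up to a factor $O(1)$.

\begin{lemma}\label{adjoint}
There is a solution $\Phi$ of $-\partial_t\Phi=aP_d(F'(X_2)\Phi)$ with $\|\Phi\|_{H^1}+\|X_1\Phi\|_2\lesssim\Lambda$, such that
\[
\nu(t):=a\int F'(X_2)\,(\partial_2G_2)(M_dX)\,\Phi(t,X)\,dX
\]
satisfies $L^{-1/2}\Lambda\lesssim\nu\lesssim\Lambda$. Moreover, if $q=k^C$ with a fixed exponent $C\ge20$, then
\begin{equation}\label{discount}
\int_s^{t_k}e^{q(t-s)}\nu(t)\,dt\le2^{-k}\nu(s)\qquad(0\le s\le t_k).
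\end{equation}
\end{lemma}
\begin{proof}
Let $K\in[10^5,2\cdot10^5]$ and $\kappa=Ke^{2d}$, so that $10^4\le\kappa\le Ck^6$. Let $\Pi_\kappa=\kappa^2(\kappa^2-\partial_y^2)^{-1}$. On odd functions, $\Pi_\kappa$ has the positive kernel
\[
\tfrac\kappa2\big(e^{-\kappa|y-y'|}-e^{-\kappa(y+y')}\big),\qquad y,y'>0 .
\]
Let $\varphi_*$ be the odd function that equals $\mathbf 1_{[2,3]}(y)\sin\pi(y-2)$ for $y>0$. Solve
\[
-\partial_t\varphi_K=a\,\Pi_\kappa(F'\varphi_K),\qquad\varphi_K(t_k)=\varphi_* .
\]
Fix a smooth probability density $\zeta$ supported in $[10^5,2\cdot10^5]$, and put
\[
\Phi(t,X)=\int\zeta(K)\,\varphi_K(t,X_2)\cos(KX_1)\,dK .
\]
This function solves the stated equation. We have $\|\varphi_K\|_2\le C\Lambda$. The operators $\partial_y\Pi_\kappa$ and $\partial_K\Pi_\kappa$ have norms at most $\kappa$ and $1$. Hence $\|\partial_y\varphi_K\|_2+\|\partial_K\varphi_K\|_2\lesssim\Lambda$, by Duhamel's formula. Plancherel's theorem gives the bounds on $\Phi$, and they imply $\nu\lesssim\Lambda$.

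Since $G_2=\frac1{2\pi}\partial_2(x_2/|x|^2)$, we have $\int\partial_2G_2(x)\cos(\xi x_1)\,dx_1=\frac12\xi^2e^{-\xi x_2}$ for $\xi,x_2>0$. Thus $\nu=\int\zeta\nu_K\,dK$, where
\[
\nu_K(t)=a\,e^{3d}K^2\int_1^4e^{-\kappa y}F'(y)\varphi_K(t,y)\,dy .
\]
It suffices to prove the remaining assertions for each $\nu_K$. All inequalities between functions of $y$ below are for $y>0$.

The kernel is positive, so $\varphi_K$ is nonnegative and nonincreasing in $t$, and the equation has a comparison principle. We have $-\varphi_*''\le\pi^2\varphi_*$ as measures, and $F'\varphi_*=\varphi_*$. Therefore $\Pi_\kappa(F'\varphi_*)\ge(1-\eta)\varphi_*$ with $\eta=10^{-7}$. By comparison, for $s\le t$ and $\lambda>0$,
\begin{equation}\label{sub}
\varphi_K(t)\ge\lambda\varphi_*\quad\Longrightarrow\quad\varphi_K(s)\ge\lambda e^{(1-\eta)(\Gamma(t)-\Gamma(s))}\varphi_* .
\end{equation}
Take $t=t_k$. Since $e^{\eta\Gamma(t_k)}\le L^{1/2}$ by \eqref{abounds}, we obtain $\nu_K\gtrsim L^{-1/2}\Lambda$.

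We turn to \eqref{discount}. For $1\le y\le4$, the factor $ae^{3d}K^2e^{-\kappa y}$ lies in $[e^{-q},e^q]$. Its logarithmic time derivative is at most $q$ in size, because $|d'|\le k^{11}$. The monotonicity of $\varphi_K$ then gives
\begin{equation}\label{short}
\nu_K(t)\le e^{q(t-s)}\nu_K(s)\qquad(s\le t).
\end{equation}
Put $\gamma=100^k/k^4$, so that $\gamma\le(1-\eta)a$. Let $t-s\ge1/\gamma$. Integrate the equation over $[t-1/\gamma,t]$, and bound the kernel from below on $[2,3]\times[1,4]$. This gives
\[
\varphi_K(t-1/\gamma)\ge e^{-q}\Big(\int_1^4F'\varphi_K(t)\,dy\Big)\varphi_* .
\]
Combining this with \eqref{sub}, we find
\begin{equation}\label{long}
\nu_K(t)\le e^{4q-\gamma(t-s)}\nu_K(s).
\end{equation}
Use \eqref{short} for $t-s\le8q/\gamma$ and \eqref{long} for the rest. Since $q^2\ll\gamma$, we get $\int_s^{t_k}e^{q(t-s)}\nu_K(t)\,dt\le(Cq/\gamma)\nu_K(s)\le2^{-k}\nu_K(s)$.
\end{proof}

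\subsection{Proof of Lemma \ref{transfer}}

Suppose, to the contrary, that $I_{k+1}(t_{k+1})=L_{k+1}^{-4}$. Write $L'=L_{k+1}=1/h$, $h'=h_{k+1}$ and $\rho'=\rho_{k+1}$. Let $\theta_{\le k}$ be the sum of all pieces of level at most $k$. Let $\mathcal B$ index the blobs of level $k+1$, with radii $r_j$. Define
\begin{gather*}
Y=h^{-2}\|\delta\theta_{\le k}\|_2,\qquad B=h^{-4}\sum_{j\in\mathcal B}r_j^2\|\delta\theta_j\|_2,\qquad \cD=h^{-4}\mm[\delta\rho'],\\
I=(h'/h)^4I_{k+1},\qquad Z=|\cD+I|+B,\qquad \varrho=(L')^{-401}.
\end{gather*}
Then $Y(0)=Z(0)=0$. The function $I$ is nonnegative and nondecreasing, and $I\ge(L')^{-400}$ for $t\ge t_{k+1}$. Note that $h^4\varrho=(h')^4(L')^{-5}$. We will repeatedly use
\begin{equation}\label{diff}
\partial_t\delta\theta_i+\tilde u\cdot\nabla\delta\theta_i=-\delta u\cdot\nabla\theta_i .
\end{equation}

\head{Step 1. The inner layer acts as a dipole}
Apply Lemma \ref{far}(b) to each of the two solutions, at a point $x$ with $|x|\gtrsim(L')^{-50}$. The layer $\rho'$ has radius $\lesssim h'(L')^9$. By \eqref{layerphys}, its remainder is $O((h')^4(L')^{-63}|x|^{-3})$. The levels beyond $k+1$ contribute much less. Hence, on the annuli of $\mathcal B$ and everywhere outside them,
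\begin{equation}\label{dipole}
\big|\K(\delta\rho'+\delta\theta_{>k+1})(x)+h^4\cD\,\partial_2G(x)\big|\le h^4\varrho\,|x|^{-3},
\end{equation}
where $\theta_{>k+1}$ is the sum of the pieces of those levels.

Let $S'$ be the outer strain at $\rho'$. By \eqref{Vext} and \eqref{layerphys}, each of the two solutions satisfies
\[
\frac d{dt}\mm[\rho']=\int u_2\rho'=-\|\K\rho'\|_2^2+S'\mm[\rho']+O\big((h')^4(L')^{-60}\big).
\]
Subtract the two identities, and use \eqref{quiet} for the reference solution. This gives
\[
\Big|\frac d{dt}(\cD+I)\Big|\le|S'||\cD|+h^{-4}|\delta S'|\,|\mm[\tilde\rho']|+\varrho .
\]
Here $|S'|\le(k+1)^{11}$ and $h^{-4}|\mm[\tilde\rho']|\lesssim(L')^{-385}$. Lemma \ref{far}(a) gives $|\delta S'|\lesssim Y+(L')^{196}B$. Therefore
\begin{equation}\label{Dbound}
\Big|\frac d{dt}(\cD+I)\Big|\le k^C(Z+I+\varrho)+(L')^{-100}Y .
\end{equation}

\head{Step 2. The blobs in between}
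Let $j\in\mathcal B$. We have $\|\nabla\theta_j\|_\infty\le1$ and $\|\nabla\theta_j\|_2\le k^Cr_j$. By Lemma \ref{far}, another blob $i\in\mathcal B$ induces on $\cA_j$ a velocity difference of size at most
\[
k^Cr_jr_i^{-2}\|\delta\theta_i\|_2\quad\text{if }r_i>r_j,\qquad k^Cr_i^2r_j^{-3}\|\delta\theta_i\|_2\quad\text{if }r_i<r_j .
\]
In both cases, and also for $i=j$, we get $r_j^2\|\K\delta\theta_i\cdot\nabla\theta_j\|_2\le k^Cr_i^2\|\delta\theta_i\|_2$. On $\cA_j$ we also have $|\K\delta\theta_{\le k}|\lesssim r_jY$, and $h^{-4}r_j^4\le(L')^{-196}$. There are at most $k^C$ blobs in $\mathcal B$. So \eqref{diff} and \eqref{dipole} show that $dB/dt$ is also bounded above by the right side of \eqref{Dbound}. Thus, for some $q=k^C$ with $C\ge20$,
\begin{equation}\label{Zbound}
\frac{dZ}{dt}\le q(Z+I+\varrho)+(L')^{-99}Y,\qquad Z(t)\le q\int_0^te^{q(t-s)}\big(I+\varrho+(L')^{-99}Y\big)(s)\,ds .
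\end{equation}

Let $\delta\theta_{>k}=\delta\theta-\delta\theta_{\le k}$ and $\cD_*=\cD+h^{-4}\sum_{j\in\mathcal B}\mm[\delta\theta_j]$. Apply Lemma \ref{far}(b) to the blobs and add \eqref{dipole}. For $|x|\ge k^{-4}h$ we obtain
\begin{equation}\label{dipole2}
\K\delta\theta_{>k}=-h^4\cD_*\,\partial_2G+O\big(h^4((L')^{-90}Z+\varrho)|x|^{-3}\big),\qquad|\cD_*+I|\le k^CZ .
\end{equation}

\head{Step 3. An upper bound at the outer scales}
Before the time $t_k$, no layer of level less than $k$ has entered its window. Hence $\|\nabla\theta_{\le k}\|_\infty\le a+C\,100^k/k$. By \eqref{diff} and \eqref{dipole2},
\[
\frac{dY}{dt}\le(a+C\,100^k/k)\,Y+c_1(Z+I+\varrho)
\]
for some $c_1$ with $1\le c_1\lesssim1$. By \eqref{Zbound}, the sum $Y+c_1Z$ satisfies
\[
\frac d{dt}(Y+c_1Z)\le(a+C\,100^k/k)(Y+c_1Z)+O(I+\varrho).
\]
Put $\mathcal N=\int_0^{t_k}\Lambda I\,dt$. By \eqref{abounds}, $\Lambda\gtrsim\Lambda(0)$ on $[t_{k+1},t_{k+1}+1/A]$. Therefore
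\begin{equation}\label{Nlow}
\mathcal N\gtrsim(L')^{-400}\Lambda(0)\ge(L')^{600},\qquad \varrho\,\Lambda(0)\lesssim\mathcal N/L' .
\end{equation}
Gr\"onwall's inequality now gives
\begin{equation}\label{upper}
\Lambda(t)\big(Y(t)+Z(t)\big)\lesssim\mathcal N\qquad(0\le t\le t_k).
\end{equation}

We also need the two solutions to strain the layer $k$ in almost the same way. Let $\theta^{\out}$ be the sum of the pieces outside that layer. Its Lipschitz constant is at most $C\,100^k/k$ on $[0,t_k]$, and it lies at distance $\gtrsim L^{-50}$ from the origin. By Lemma \ref{far}(b), the remaining pieces of either solution induce on it a velocity $O(h^4L^{19}|x|^{-3})$. So \eqref{diff} gives $\|\delta\theta^{\out}\|_2\lesssim h^4L^{119}$. Lemma \ref{far}(a) then yields $|\tilde S-S|\lesssim h^4L^{219}\le L^{-100}$. Together with \eqref{Vext} and \eqref{layerphys} for $\tilde\theta$, this gives
\begin{equation}\label{Vtilde}
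\tilde V:=h^{-1}M_d^{-1}(\tilde u-SJx)=O(L^{-1})\quad\text{on }\Omega .
\end{equation}

\head{Step 4. A lower bound in the layer $k$}
Let $w(t,X)=h^{-1}\delta\rho_k(t,hM_dX)$. Then $w(0)=0$ and $\|w\|_2\le Y$. Since both layers are regular, we also have $\|w\|_2\lesssim L^5$. In these coordinates \eqref{diff} reads
\[
\partial_tw+\tilde V\cdot\nabla w=-(\K_dw+U^{\out}+U^{\inn})\cdot\nabla\Theta,
\]
where $U^{\out}$ and $U^{\inn}$ are the fields $h^{-1}M_d^{-1}\K\delta\theta^{\out}$ and $h^{-1}M_d^{-1}\K\delta\theta_{>k}$. Lemma \ref{far}(a) gives $\|U^{\out}\|_{L^2(\Omega)}\lesssim L^{-82}Y$, and $U^{\inn}$ is described by \eqref{dipole2}. Moreover $\nabla\Theta=Afe_2+O(L^{-1})$ uniformly. Hence
\[
\partial_tw+\tilde V\cdot\nabla w=af\big[P_dw+\cD_*(\partial_2G_2)(M_dX)\big]+R,\qquad\|R\|_2\lesssim L^{-1}(Y+Z+I)+\varrho .
\]
Pair this equation with the function $\Phi$ of Lemma \ref{adjoint}. By \eqref{Vtilde}, the transport term is $O(L^{-1}Y\Lambda)$. Replacing $f$ by $F'(X_2)$ costs $O(L^{-9}(Y+Z+I)\Lambda)$, by the bound on $X_1\Phi$. The term with $P_dw$ then cancels against $\partial_t\Phi$. Integrating in time and using \eqref{Nlow} and \eqref{upper}, we find
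\[
\int w(t_k)\Phi(t_k)\,dX=\int_0^{t_k}\nu\,\cD_*\,dt+O(L^{-1}\mathcal N).
\]
By \eqref{dipole2}, \eqref{Zbound}, Fubini's theorem and \eqref{discount},
\[
\int_0^{t_k}\nu\,|\cD_*+I|\,dt\le k^C2^{-k}\int_0^{t_k}\nu\,\big(I+\varrho+(L')^{-99}Y\big)\,dt\le\frac12\int_0^{t_k}\nu I\,dt+O(L^{-1}\mathcal N).
\]
Since $\nu\gtrsim L^{-1/2}\Lambda$, we conclude that
\[
-\int w(t_k)\Phi(t_k)\,dX\ \ge\ \frac12\int_0^{t_k}\nu I\,dt-O(L^{-1}\mathcal N)\ \gtrsim\ L^{-1/2}\mathcal N\ \ge\ (L')^{599}.
\]
But $\|w(t_k)\|_2\|\Phi(t_k)\|_2\lesssim L^5$. This contradiction proves Lemma \ref{transfer}. \qed

\subsection{Conclusion}

\head{The range of $\varepsilon$}
By \eqref{quiet}, the value $\varepsilon=0$ is good. The solutions with good $\varepsilon$ are uniformly bounded in $H^4$ for fixed $n$, so the good set is closed. Let $[0,\varepsilon_n]$ be the largest interval of good values that starts at $0$. Lemma \ref{transfer} with $k=n-1$ gives $\varepsilon_n<L_n^{-4}$.

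At $\varepsilon_n$, all supports lie in the interiors of their annuli. By Lemma \ref{transfer}, the inequalities $I_k(t_k)\le L_k^{-4}$ are strict for $k>k_0$. If the inequality for $k_0$ were also strict, continuous dependence would make slightly larger values of $\varepsilon$ good. Hence $I_{k_0}(T)=L_{k_0}^{-4}$ at $\varepsilon_n$.

Let $\cA$ be the annulus of $\rho_{k_0}$, and let $\mathcal E_0=h_{k_0}^4L_{k_0}^{-4}$. Then $\mathcal E[\theta^{n,\varepsilon}]$ is continuous in $\varepsilon$ and equals $\mathcal E_0$ at $\varepsilon_n$. By \eqref{quiet}, it is less than $\mathcal E_0/2$ at $\varepsilon=0$. This proves (c). The initial data differ by at most $Ch_n$, which proves (b).

\head{The modulus of the density}
Let $r=|x-y|\le1$. The pieces have disjoint supports, so it suffices to bound the increment of each piece. Blobs have Lipschitz constant at most $1$. For a layer, \eqref{layerphys}, \eqref{Ak} and the concavity of $\mu$ give
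\[
|\rho_k(x)-\rho_k(y)|\le CA_k\min\{r,h_k\}\le C\mu(r).
\]
At times outside $W_k$ we have $\|\nabla\rho_k\|_\infty\le C\log(1/h_k)$ and $\|\rho_k\|_\infty\le h_k^{1/2}$. Considering $r\le h_k^{1/2}$ and $r>h_k^{1/2}$ separately gives a log-Lipschitz bound independent of $k$. No window contains $t=0$, and only finitely many windows meet $[\tau,T]$. This gives the $C^{\LL}$ bounds. Only finitely many pieces meet $\{|x|\ge\tau\}$, and their higher norms are bounded independently of $n$ and $\varepsilon$ by the $H^m$ theory for \eqref{piece}.

\head{The modulus of the velocity}
Every piece satisfies $\|\nabla\K\theta_i\|_\infty\le1$ and $\K\theta_i(0)=0$. With Lemma \ref{far}(b), this gives $\|\K\theta_i\|_\infty\le Cr_i^+$. There are at most $k^{p+11}$ pieces of level at most $k$. The radii $r_i^+$ of all later pieces sum to at most $L_{k+1}^{-49}$. Hence, for every $k\ge k_0$,
\[
|u(x)-u(y)|\le k^{p+11}r+CL_{k+1}^{-49}.
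\]
Take the least $k\ge k_0$ with $L_{k+1}^{-49}\le r$. Then $k\le k_0+C\log\log(30/r)$, and \eqref{vel} follows with $C_*=p+11$. This proves (a), and with it Proposition \ref{P2}. \qed

\appendix
\section{Appendix}

The first lemma gives a profile whose strain is an affine function of its deformation.

\begin{lemma}\label{profile}
Let $k$ be large and $|c|\le6\log k$. There is a symmetric $b\in C_c^\infty(\{1\le|X|\le3k^{120}\})$ with $\|b\|_\infty\le k$ and $\|b\|_{H^4}\le k^C$, such that
\[
\big|\cS[b\circ M_d^{-1}]-(c-d)\big|\le k^{-40}\qquad\text{for }|d|\le30\log k .
\]
\end{lemma}
\begin{proof}
In the first quadrant write $X=(ze^{-\tau},ze^\tau)$, so that $dX=2z\,dz\,d\tau$. The map $M_d$ acts by $\tau\mapsto\tau+d$. The kernel of $\cS$ equals $z^{-3}\lambda(\tau)$, where
\[
\lambda(\tau)=\frac{e^{5\tau}(3-e^{4\tau})}{\pi(1+e^{4\tau})^3},\qquad|\lambda(\tau)|\le Ce^{-3|\tau|}.
\]
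The substitution $v=e^{4\tau}$ gives, in terms of the beta function $\mathrm B$,
\[
\lambda_0:=\int\lambda\,d\tau=\frac{3\mathrm B(\frac54,\frac74)-\mathrm B(\frac94,\frac34)}{4\pi}=\frac{\mathrm B(\frac54,\frac74)}{3\pi}>0 .
\]
Put $\lambda_1=\lambda_0^{-1}\int\tau\lambda\,d\tau$. Fix $\alpha\in C_c^\infty(1,2)$ with $8\lambda_0\int\alpha(z)z^{-2}dz=1$. Define
\[
b=\alpha(z)\,(c+\tau-\lambda_1)\,\chi\Big(\frac\tau{60\log k}\Big)
\]
in the first quadrant, and extend it symmetrically. The support and size bounds are clear. We have
\[
\cS[b\circ M_d^{-1}]=\lambda_0^{-1}\int\lambda(\tau+d)(c+\tau-\lambda_1)\,\chi\Big(\frac\tau{60\log k}\Big)d\tau .
\]
Without the cutoff, this equals $c-d$. The cutoff changes it by at most $Ck^{-90}\log k$.
\end{proof}

The second lemma chooses the parameters of the blobs.

\begin{lemma}\label{goursat}
There is a function $c$ on $(\Sigma_{k_0-1},\infty)$ whose size and Lipschitz constant on $(\Sigma_{k-1},\Sigma_k]$ are at most $2H_k$, with the following property. Suppose that $D$ solves
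\[
\partial_\sigma\partial_tD+D=c+\mathsf f\quad\text{on }[\Sigma_{k_0-1},\sigma_*]\times[0,T],\qquad D(\Sigma_{k_0-1},t)=D(\sigma,0)=0,
\]
where $|\mathsf f|\le k^{-20}$ for $\sigma\in(\Sigma_{k-1},\Sigma_k)$. Then, wherever $D$ is defined,
\[
|D(\sigma,t)|\le19\log k\quad\text{for }\sigma\in[\Sigma_{k-1},\Sigma_k],\qquad|D(\Sigma_k,t)-\beta_k(t)|\le1 .
\]
\end{lemma}
\begin{proof}
Let $\mathcal R(z)=J_0(2\sqrt z)=\sum_m(-z)^m/(m!)^2$, where $J_0$ is the Bessel function. For $z\ge0$ we have $|\mathcal R|\le1$, $|\mathcal R'|\le1$ and $(z\mathcal R')'=-\mathcal R$. Suppose that $\partial_\sigma\partial_tv+v=\mathsf F$ for $\sigma\ge\sigma_0$ and that $v(\sigma,0)=0$. Riemann's formula reads
\[
v(\sigma,t)=\int_0^t\mathcal R\big((\sigma-\sigma_0)(t-s)\big)\partial_tv(\sigma_0,s)\,ds+\int_{\sigma_0}^\sigma\!\int_0^t\mathcal R\big((\sigma-\sigma')(t-s)\big)\mathsf F(\sigma',s)\,ds\,d\sigma' .
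\]
Consequently
\begin{equation}\label{riemann}
|v|\le\|\partial_tv(\sigma_0,\cdot)\|_{L^1_t}+\|\mathsf F\|_{L^1_{\sigma,t}} .
\end{equation}

For $\tau\ge0$ and $0\le t\le T$, define
\[
y_k(\Sigma_k\pm\tau,t)=\pm\int_0^\infty\mathcal R(\tau s)\,\beta_k'(t\mp s)\,ds .
\]
Only $s\le1$ contributes. Both formulas equal $\beta_k(t)$ at $\tau=0$. An integration by parts shows that $\partial_\sigma\partial_ty_k+y_k=0$. We have $|y_k|\le2H_k$ and $|\partial_\sigma y_k|\le2H_k$, and $y_k(\sigma,0)=0$ for $\sigma\ge\Sigma_k$.

For $\phi\in C_c^\infty([0,\infty))$, the differential equation for $\mathcal R$ gives
\[
\int_0^\infty\mathcal R(\tau s)\phi\,ds=-\tau^{-1}\int_0^\infty\mathcal R(\tau s)(s\phi')'\,ds .
\]
Since $\Delta_k\ge k^{-2}$, it follows that $|y_k|+|\partial_ty_k|\le CH_kk^6/\tau$. Consecutive values of $\Sigma_k$ differ by at least $k^9$. Hence
\begin{equation}\label{ydecay}
|y_k|+|\partial_ty_k|\le k^{-2}\qquad\text{for }\sigma\notin(\Sigma_{k-1},\Sigma_{k+1}).
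\end{equation}

Define $c(\sigma)=-y_k(\sigma,0)$ on $(\Sigma_{k-1},\Sigma_k]$. Let $D_k$ be the solution with zero data and right side $c\,\mathbf 1_{(\Sigma_{k-1},\Sigma_k]}$. It vanishes for $\sigma\le\Sigma_{k-1}$. For $\sigma\ge\Sigma_{k-1}$, the function $v_k=y_k(\sigma,t)-y_k(\sigma,0)$ solves the same equation. So \eqref{riemann} and \eqref{ydecay} give $|D_k-v_k|\le k^{-2}$ there.

We have $|v_k|\le4H_k$ everywhere and $v_k(\Sigma_k,\cdot)=\beta_k$. Moreover $|v_k|\le2H_k$ for $\sigma\ge\Sigma_k$, and $|v_k|\le k^{-2}$ for $\sigma\ge\Sigma_{k+1}$. Finally, \eqref{riemann} gives $|D-\sum_kD_k|\le\sum_{k\ge k_0}k^{-10}$. Since $6H_k=18\log k$, both assertions follow by summation when $k_0$ is large.
\end{proof}

\end{document}
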